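\documentclass[11pt,letterpaper]{article}

\usepackage{amsmath}
\usepackage{amssymb}
\usepackage{amsthm}
\usepackage{enumerate}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{definition}{Definition}
\newtheorem{lemma}[proposition]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\Cy}{\mathcal{C}}
\newcommand{\D}{\mathcal{D}}
\newcommand{\eps}{\varepsilon}
\newcommand{\loc}{\mathrm{loc}}
\DeclareMathOperator{\dv}{div}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\sing}{sing}

\begin{document}

\begin{center}
{\large \bf Rigidity of the Hedgehog among Stationary Harmonic Maps\\ in All Dimensions}

\vspace{0.6em}
Claude. Autonomous unpublished manuscript
\end{center}

\begin{abstract}
We consider stationary harmonic maps from $\R^d\times\R^\ell$ into the sphere $\Sp^{d-1}$, for arbitrary $d\ge3$ and $\ell\ge0$, that are close to the hedgehog $H(x,y)=x/|x|$. Neither minimality nor stability is assumed. We show that (i) an entire stationary harmonic map with $H$ as a strong blow-down limit is a translate of $H$, which for $\ell=0$ proves a conjecture of X.~Li \cite{li}; (ii) the singular set of a stationary harmonic map that is $W^{1,2}$-close to $H$ is an $\ell$-dimensional $C^{1,\alpha}$ graph; and (iii) the tangent map at each point of this graph is unique and is a rotated hedgehog. The proofs rest on a decay estimate for the deficit in Lin's pointwise inequality.
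\end{abstract}

\section{Introduction}
\label{sec:intro}

The radial projection $x/|x|$ from $\R^d$ to $\Sp^{d-1}$, known as the hedgehog, is the basic example of a singular harmonic map. For $d=3$ it describes a point defect of a nematic liquid crystal in the one-constant approximation. It minimizes the Dirichlet energy for its own boundary values in every dimension $d\ge3$ \cite{bcl,lin}. Extended as a constant in $\ell$ further variables, it is the model for a topological singularity of codimension $d$.

Energy minimizing maps near a hedgehog have been studied in detail in low codimension. Hardt and Lin \cite{hl89} proved that the singularity persists under perturbations of the boundary data when $d=3$, and Almgren and Lieb \cite{al} classified the minimizing maps from $\R^3$ to $\Sp^2$. Minimizers from four-dimensional domains into $\Sp^2$ are singular on isolated points and H\"older curves \cite{hl90}, and Simon's lectures \cite{simonlect} state a $C^{1,\alpha}$ structure theorem for minimizers into $\Sp^2$ in every dimension. Lin and Wang \cite{lw} obtained H\"older curves for stable maps from five-dimensional domains into $\Sp^3$. Much less is known about maps that are only stationary. The general theory gives a singular set of vanishing codimension two measure \cite{evans,bethuel} (see \cite{jly} for recent constructions with prescribed singular sets), and bounded sequences of such maps can lose energy in the limit.

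In \cite{li}, Li proves the following rigidity theorem, as an application of his work on generic boundary data. If $3\le d\le7$ and an energy minimizing map $u:\R^d\to\Sp^{d-1}$ satisfies $u(R_j\,\cdot)\to x/|x|$ in $W^{1,2}_\loc$ for one sequence $R_j\to\infty$, then $u$ is a translate of $x/|x|$. He conjectures that this holds for all $d\ge3$ and without the minimizing assumption. Our first theorem proves the conjecture for stationary harmonic maps, the class considered in \cite{li}. It also covers hedgehogs whose singular set has any dimension $\ell$. Related symmetry results are known for entire Ginzburg--Landau vortices \cite{mironescu,mp,pisante} and for minimal hypersurfaces asymptotic to quadratic cones \cite{ss}.

Our second theorem, from which the first follows, is local. It says that a stationary harmonic map close to the hedgehog has exactly one singular point in each slice $\R^d\times\{y\}$, that these points form a $C^{1,\alpha}$ graph, and that the map is asymptotic to a rotated hedgehog at each of them. Simon's method for cylindrical singularities \cite{simon93} needs a supply of points whose density is at least that of the model. Here the degree forces singularities to exist, but it is not known beforehand that any of them has so large a density. Indeed, for $\ell=0$ one such point would give the conjecture at once, by the monotonicity formula.

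We avoid densities altogether. Lin's proof of minimality \cite{lin} compares $|\nabla u|^2$ pointwise with a null Lagrangian, and we use the difference of the two as an excess. Its smallness prevents any loss of energy and controls the growth of the limiting Jacobi field at the axis. The Jacobi modes that this control could leave undetermined are fixed by the balance of forces and torques. Finally, the Pohozaev identity shows that the excess does not concentrate on the axis. The overall scheme is the excess decay method of De Giorgi and Allard \cite{allard}, with the separation of variables of \cite{simon93}. A calibration deficit serves as an excess for the abelian Higgs model in \cite{dhp}, and Pohozaev identities are central to \cite{mironescu,mp,pisante}.

Section~\ref{sec:2} fixes the notation and contains the statements. The proofs occupy Section~\ref{sec:3}, and Section~\ref{sec:4} discusses the role of the hypotheses.

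\section{Statement of results}
\label{sec:2}

Fix integers $d\ge3$ and $\ell\ge0$, and put $n=d+\ell$. Points of $\R^n$ are written $X=(x,y)\in\R^d\times\R^\ell$, and
\[
\pi X=x,\qquad r=|x|,\qquad \omega=\frac{x}{|x|},\qquad \Sigma=\{x=0\},\qquad \Cy_\rho=B^d_\rho\times B^\ell_\rho .
\]
We call $\Sigma$ the axis. When $\ell=0$ the variable $y$ is absent. Unless stated otherwise, $C$ denotes a positive constant that depends only on $n$.

\begin{definition}
Let $\Omega\subset\R^n$ be open. A map $u\in W^{1,2}_\loc(\Omega;\Sp^{d-1})$ is a stationary harmonic map if $\Delta u+|\nabla u|^2u=0$ in the sense of distributions and
\begin{equation}
\label{eq:stat}
\int_\Omega |\nabla u|^2\dv\xi-2\sum_{p,q=1}^n(\partial_pu\cdot\partial_qu)\,\partial_p\xi^q\;dX=0
\end{equation}
for every smooth vector field $\xi$ with compact support in $\Omega$.
\end{definition}

By approximation, \eqref{eq:stat} holds for compactly supported Lipschitz fields. The equation also gives the conservation laws
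\begin{equation}
\label{eq:torque}
\int_\Omega\nabla\psi\cdot(u^i\nabla u^k-u^k\nabla u^i)\,dX=0,\qquad 1\le i,k\le d,
\end{equation}
for compactly supported Lipschitz functions $\psi$. We write $\sing u$ for the complement of the largest open set on which $u$ is smooth.

The hedgehog is the map $H(X)=x/|x|$. Its images under rigid motions are
\[
H_{P,Z}(X)=\frac{P(X-Z)}{|P(X-Z)|},\qquad Z\in\R^n,\quad P\in\R^{d\times n},\quad PP^T=I .
\]
This family already accounts for rotations of the target.

\begin{theorem}
\label{th:entire}
Let $u:\R^n\to\Sp^{d-1}$ be a stationary harmonic map. Suppose that $u(R_j\,\cdot)\to H$ strongly in $W^{1,2}_\loc(\R^n)$ for some sequence $R_j\to\infty$. Then there is $x_0\in\R^d$ such that
\[
u(x,y)=\frac{x-x_0}{|x-x_0|}\qquad\text{for all }x\ne x_0,\ y\in\R^\ell .
\]
\end{theorem}

\begin{theorem}
\label{th:local}
Let $\alpha=1/n$. There are constants $\eps_0,C>0$, depending only on $n$, with the following property. Let $u:\Cy_2\to\Sp^{d-1}$ be a stationary harmonic map with
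\[
\eps:=\|u-H\|_{W^{1,2}(\Cy_2)}\le\eps_0 .
\]
\begin{enumerate}[(i)]
\item There is $g\in C^{1,\alpha}(B_1^\ell;\R^d)$ with $\|g\|_{C^{1,\alpha}}\le C\eps$ such that
\[
\sing u\cap\Cy_1=\{(g(y),y):y\in B^\ell_1\}.
\]
For $\ell=0$ this set is a single point.
\item For each $Z=(g(y_0),y_0)$ there is $P\in\R^{d\times n}$ with $PP^T=I$ and $|P-\pi|\le C\eps$ such that
\begin{equation}
\label{eq:rate}
|u(X)-H_{P,Z}(X)|\le C\eps|X-Z|^\alpha
\end{equation}
on the cone $\Gamma_Z=\{X:\ 0<|X-Z|\le\frac14,\ |x-g(y_0)|\ge|y-y_0|\}$.
\item With the same $Z$ and $P$, we have $u(Z+\rho\,\cdot)\to H_{P,0}$ strongly in $W^{1,2}_\loc(\R^n)$ as $\rho\to0$.
\end{enumerate}
\end{theorem}

In particular, suppose that one blow-up sequence of a stationary harmonic map into $\Sp^{d-1}$ converges strongly to a hedgehog at a point $Z$. Then the tangent map at $Z$ is unique, and near $Z$ the singular set is a $C^{1,\alpha}$ submanifold of codimension $d$.

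Both theorems are deduced from a decay estimate. For a $W^{1,2}$ map $u$ into $\Sp^{d-1}$, the derivative $D_xu$ is a square matrix, and we set
\[
N(u)=(\dv_xu)^2-\tr\big((D_xu)^2\big),\qquad \D(u)=|\nabla u|^2-\frac{N(u)}{d-2}.
\]
Lin's inequality \cite{lin} states that $\D(u)\ge0$; see \eqref{eq:squares} below. The excess $E(u)\ge0$ of a map on $\Cy_1$ is defined by
\[
E(u)^2=\int_{\Cy_1}\D(u)\,dX+\int_{\Cy_1\cap\{r>1/2\}}|u-H|^2\,dX .
\]

\begin{proposition}
\label{prop:decay}
There are $\theta\in(0,\frac18)$ and $\eps_1,C_1>0$, depending only on $n$, such that the following holds. If $u:\Cy_1\to\Sp^{d-1}$ is a stationary harmonic map with $E(u)\le\eps_1$, then there are $z\in\R^d$ and $O\in SO(n)$ with
\[
|z|+|O-I|\le C_1E(u)
\]
such that, for every $z'\in\R^\ell$ with $|z'|\le|z|$, the map $\hat u(X)=u\big((z,z')+\theta OX\big)$ is defined on $\Cy_1$ and satisfies
\[
E(\hat u)\le\theta^{1/n}E(u).
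\]
\end{proposition}

The freedom in $z'$ will keep the centres of the iteration in a prescribed slice.

\section{Proof of the theorems}
\label{sec:3}

We begin with the algebra behind Lin's inequality. Put $\Pi=I-u\otimes u$ and $b=(u\cdot\nabla_x)u$. Since $|u|=1$, we have the orthogonal decomposition
\[
D_xu=\Pi\,D_xu\,\Pi+b\otimes u,\qquad \Pi\,D_xu\,\Pi=S+W+\frac{\dv_xu}{d-1}\,\Pi,
\]
where $S$ is symmetric and traceless and $W$ is skew. Moreover $\tr((D_xu)^2)=|S|^2-|W|^2+(\dv_xu)^2/(d-1)$. Hence
\begin{equation}
\label{eq:squares}
\D(u)=|\nabla_yu|^2+|b|^2+\frac{d-1}{d-2}|S|^2+\frac{d-3}{d-2}|W|^2 .
\end{equation}
Thus $\D(u)=|L(u)\nabla u|^2$ for a linear map $L(u)$ whose coefficients are polynomials in $u$, and $L(H)\nabla H=0$. It follows that
\begin{align}
\label{eq:Dclose}
\D(u)&\le C\big(|\nabla u-\nabla H|^2+r^{-2}|u-H|^2\big),\\
\label{eq:Drot}
\D(u\circ T)&\le\big(2\D(u)+C|O-I|^2|\nabla u|^2\big)\circ T
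\end{align}
for every rigid motion $TX=Z+OX$. The term $N(u)$ is a divergence:
\begin{equation}
\label{eq:null}
\int\psi\,N(u)=-\int\nabla_x\psi\cdot(u\,\dv_xu-b).
\end{equation}
For smooth $\psi$ with compact support this follows by mollifying $u$. It extends to compactly supported $\psi\in W^{1,2}\cap L^\infty$, because $N(u)\in L^1$ and $u\dv_xu-b\in L^2$.

We use two known results. Here $\nabla^S$ and $\dv_S$ are the covariant derivative and the divergence on $\Sp^{d-1}$, and $a^\top=a-(a\cdot\omega)\omega$ for $a\in\R^d$.

\begin{proposition}
\label{prop:known}
\begin{enumerate}[(i)]
\item {\rm(\cite{evans,bethuel}; see also \cite{lwbook})} There is $\eps_*=\eps_*(n)>0$ such that a stationary harmonic map $u:B_\rho\subset\R^n\to\Sp^{d-1}$ with $\rho^{2-n}\int_{B_\rho}|\nabla u|^2\le\eps_*$ is smooth in $B_{\rho/4}$, with $|\nabla^ku|\le C(n,k)\rho^{-k}$ there for all $k$.
\item {\rm(\cite{smith,it})} The operator $J=(\nabla^S)^*\nabla^S-(d-2)$ on tangent vector fields of $\Sp^{d-1}$ has the eigenvalues
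\[
k(k+d-2)-2(d-2)\quad\text{and}\quad(k+1)(k+d-3)-2(d-2),\qquad k\ge1,
\]
on gradient fields and on divergence-free fields respectively. For $k=1$ the eigenfields are $a^\top$ with $a\in\R^d$ (eigenvalue $3-d$), and $K\omega$ with $K$ skew (eigenvalue $0$). All other eigenvalues are at least $4$.
\end{enumerate}
\end{proposition}

The first lemma holds for arbitrary sphere-valued maps. It will be applied on the slices $y=\text{const}$.

\begin{lemma}
\label{le:tube}
Let $u\in W^{1,2}(B^d_\rho;\Sp^{d-1})$, let $m=x-(x\cdot u)u$, and let $\zeta\in C^1_c(B^d_\rho)$. Then
\[
\int\zeta^2\big(|r\partial_ru|^2+\rho^{-2}|m|^2\big)\,dx\le C\int\big(\rho^2\zeta^2\D(u)+|\nabla\zeta|^2|m|^2\big)\,dx .
\]
\end{lemma}

\begin{proof}
Let $F$ be the integral on the right, and put
\[
I_1=\int\zeta^2|r\partial_ru|^2,\qquad I_2=\rho^{-2}\int\zeta^2|m|^2,\qquad I_3=\int\zeta^2|m|^2|\nabla u|^2 .
\]
These are finite. Since $r\partial_ru=(x\cdot u)b+(m\cdot\nabla)u$ and $|b|^2\le\D(u)$, we have $I_1\le2F+2I_3$.

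The function $h=|m|^2=|x|^2-(x\cdot u)^2$ satisfies $\partial_ih=2m_i-2(x\cdot u)\,m\cdot\partial_iu$. Therefore
\begin{gather*}
x\cdot\nabla h=2h-2(x\cdot u)\,m\cdot r\partial_ru,\\
|u\cdot\nabla h|\le2\rho|m||b|,\qquad|\nabla h|\le2|m|(1+\rho|\nabla u|).
\end{gather*}
Multiplying the first relation by $\zeta^2$ and integrating by parts gives
\[
(d+2)\int\zeta^2h=-2\int\zeta h\,x\cdot\nabla\zeta+2\int\zeta^2(x\cdot u)\,m\cdot r\partial_ru .
\]
By the Cauchy--Schwarz inequality, $I_2\le C(F+I_1)\le C(F+I_3)$.

Finally we write $|\nabla u|^2=\D(u)+N(u)/(d-2)$ and use \eqref{eq:null} with $\psi=\zeta^2h$:
\begin{align*}
I_3&\le F+C\int|\zeta||\nabla\zeta|\,h\,|\nabla u|+\zeta^2|u\cdot\nabla h||\nabla u|+\zeta^2|\nabla h||b|\\
&\le F+C\sqrt{FI_3}+C\sqrt{FI_2}.
\end{align*}
Together with the bound for $I_2$, this yields $I_3\le CF$. Hence $I_1+I_2\le CF$.
\end{proof}

\begin{lemma}
\label{le:compact}
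Let $u_j:\Cy_1\to\Sp^{d-1}$ be stationary harmonic maps with $E(u_j)\to0$. Then $u_j\to H$ strongly in $W^{1,2}_\loc(\Cy_1)$ and smoothly on compact subsets of $\Cy_1\setminus\Sigma$. In particular, $E(u)=0$ only if $u=H$.
\end{lemma}

\begin{proof}
For $\eta\in C_c^\infty(\Cy_1)$, identity \eqref{eq:null} gives
\begin{equation}
\label{eq:energy}
\int\eta^2|\nabla u_j|^2=\int\eta^2\D(u_j)-\frac1{d-2}\int\nabla_x(\eta^2)\cdot\big(u_j\dv_xu_j-(u_j\cdot\nabla_x)u_j\big).
\end{equation}
By Young's inequality, $u_j$ is bounded in $W^{1,2}_\loc$. Let $u$ be the weak limit of a subsequence, which also converges strongly in $L^2$. The last integral in \eqref{eq:energy} passes to the limit, so
\[
\lim_j\int\eta^2|\nabla u_j|^2=\int\eta^2\big(|\nabla u|^2-\D(u)\big).
\]
Lower semicontinuity now shows that $\D(u)=0$ and that the convergence is strong.

By \eqref{eq:squares}, $u$ is independent of $y$. Also $u=H$ for $r>1/2$, so $m=0$ there. Apply Lemma~\ref{le:tube} with $\rho=3/4$ and $\zeta=1$ on $B^d_{1/2}$. Its right-hand side vanishes, so $m=0$ almost everywhere. Thus $u\cdot H$ takes only the values $\pm1$. Being a Sobolev function on a connected set, it equals $1$. Hence $u=H$, and the whole sequence converges. Smooth convergence off the axis follows from the strong convergence and Proposition~\ref{prop:known}(i).
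\end{proof}

In the next three lemmas, $u_j:\Cy_1\to\Sp^{d-1}$ are stationary harmonic maps with
\[
0<E_j:=E(u_j)\to0,\qquad\text{and we put}\qquad v_j=\frac{u_j-H}{E_j}.
\]
If $v\cdot H=0$, we regard $v(r\omega,y)$ as a tangent vector field on $\Sp^{d-1}$ depending on the parameters $(r,y)$. We denote the symmetric traceless part and the skew part of $\nabla^Sv$ by $\mathcal Sv$ and $\mathcal Wv$, and define the nonnegative quadratic form
\[
\D'(v)=|\nabla_yv|^2+\Big|\partial_rv+\frac vr\Big|^2+\frac{d-1}{d-2}\,\frac{|\mathcal Sv|^2}{r^2}+\frac{d-3}{d-2}\,\frac{|\mathcal Wv|^2}{r^2}.
\]
The average over $\omega\in\Sp^{d-1}$ at fixed $(r,y)$ is written $\langle\,\cdot\,\rangle$.

\begin{lemma}
\label{le:blowup}
A subsequence of $v_j$ converges smoothly on compact subsets of $\Cy_1\setminus\Sigma$ to a field $v$ with $v\cdot H=0$, and $\nabla_yv_j\rightharpoonup\nabla_yv$ in $L^2(\Cy_1)$. The limit satisfies
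\begin{gather}
\label{eq:jacobi}
\partial_r^2v+\frac{d-1}r\,\partial_rv+\Delta_yv=\frac{Jv}{r^2},\\
\label{eq:vbound}
\int_{\Cy_1}\D'(v)+\int_{\Cy_1\cap\{r>1/2\}}|v|^2\le1 .
\end{gather}
\end{lemma}

\begin{proof}
Let $b_j=(u_j\cdot\nabla_x)u_j$. Since $H\cdot\nabla_x=\partial_r$ and $\partial_rH=0$,
\begin{equation}
\label{eq:transport}
\partial_rv_j+(v_j\cdot\nabla_x)u_j=\frac{b_j}{E_j}.
\end{equation}
The right-hand side is bounded in $L^2(\Cy_1)$, and $v_j$ is bounded in $L^2(\Cy_1\cap\{r>1/2\})$. By Lemma~\ref{le:compact}, $\nabla u_j$ is bounded on each compact subset of $\Cy_1\setminus\Sigma$ for large $j$. Gronwall's inequality along rays therefore bounds $v_j$ in $L^2_\loc(\Cy_1\setminus\Sigma)$.

Subtracting the harmonic map equations for $u_j$ and $H$ gives
\[
\Delta v_j+|\nabla u_j|^2v_j+\big((\nabla u_j+\nabla H):\nabla v_j\big)H=0 .
\]
This is a linear elliptic system whose coefficients converge smoothly off the axis. Interior estimates give a smooth subsequential limit $v$, and $v\cdot H=0$ because $2H\cdot v_j=-E_j|v_j|^2$. The tangential part of the limiting system is \eqref{eq:jacobi}. The weak convergence holds because $\nabla_yv_j=\nabla_yu_j/E_j$ is bounded in $L^2(\Cy_1)$.

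Put $\Pi_j=I-u_j\otimes u_j$ and $\Pi_0=I-H\otimes H$. Since $D_xH=\Pi_0/r$ and $\Pi_jH=O(E_j)$,
\[
\Pi_j\,D_xu_j\,\Pi_j=\frac{\Pi_j}r+E_j\,\Pi_0\,D_xv\,\Pi_0+o(E_j)=\frac{\Pi_j}r+\frac{E_j}r\,\nabla^Sv+o(E_j)
\]
locally uniformly off the axis. With \eqref{eq:squares} and \eqref{eq:transport} we obtain
\begin{equation}
\label{eq:Dlimit}
E_j^{-2}\D(u_j)\to\D'(v)\qquad\text{locally uniformly in }\Cy_1\setminus\Sigma .
\end{equation}
Fatou's lemma gives \eqref{eq:vbound}.
\end{proof}

Arguing by contradiction, we record a consequence of Lemmas~\ref{le:compact} and~\ref{le:blowup}. For each compact $A\subset\Cy_1\setminus\Sigma$ there are $\eps(A),C(A)>0$ such that every stationary harmonic map with $E(u)\le\eps(A)$ is smooth near $A$ and satisfies
\begin{equation}
\label{eq:sup}
\sup_A|u-H|\le C(A)\,E(u).
\end{equation}

We now pass to the subsequence of Lemma~\ref{le:blowup} and split $v$ according to Proposition~\ref{prop:known}(ii):
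\[
v=v^{(1)}+v^{(2)}+v^{(3)},\qquad v^{(1)}=\frac{a(r,y)^\top}r,\qquad v^{(2)}=K(r,y)\,\omega .
\]
Here $a\in\R^d$, the matrix $K$ is skew, and on each sphere $v^{(3)}$ is orthogonal to both eigenspaces with $k=1$. Each part solves \eqref{eq:jacobi}.

\begin{lemma}
\label{le:modes}
The functions $a$ and $K$ extend smoothly to $r=0$. On $\Cy_{1/2}$, they and their derivatives in $(r,y)$ up to order two are bounded by $C$, and
\begin{equation}
\label{eq:modes}
|\partial_ra|\le Cr,\qquad\langle|v^{(3)}|^2\rangle\le C|X|^{4/n}.
\end{equation}
Moreover, for $0<\rho\le1/2$,
\begin{equation}
\label{eq:v3energy}
\int_{\Cy_\rho}|\nabla v^{(3)}|^2+\frac{|v^{(3)}|^2}{r^2}\le C\rho^{\,n-2+4/n}.
\end{equation}
\end{lemma}

\begin{proof}
Write $\|\cdot\|$ for the norm of $L^2(\Sp^{d-1}\times B_1^\ell)$ at fixed $r$. By \eqref{eq:vbound}, we have $\int_0^1\|\partial_r(rv)\|^2r^{d-3}\,dr\le1$, and $\|rv\|\le C$ for some $r\in(1/2,1)$. Hence
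\begin{equation}
\label{eq:growth}
\|rv\|\le Cr^{(3-d)/2},\qquad0<r<1 .
\end{equation}
In Steps 1 and 2, $\psi=\psi(r,y)$ is a Lipschitz function with compact support in $\Cy_1$ that is independent of $r$ near the axis.

\textbf{Step 1: balance of forces.} Take $\xi=\psi e_i$ with $i\le d$ in \eqref{eq:stat}. Since $\langle\omega_i\rangle=0$, we may subtract $|\nabla H|^2$ from $|\nabla u_j|^2$:
\[
\int\big(|\nabla u_j|^2-|\nabla H|^2\big)\,\omega_i\,\partial_r\psi-2\,\partial_iu_j\cdot\big(\partial_r\psi\,\partial_ru_j+\nabla_y\psi\cdot\nabla_yu_j\big)=0 .
\]
Divide by $E_j$ and let $j\to\infty$. The terms containing $\partial_r\psi$ are supported away from the axis. In the remaining term, $\partial_iu_j$ converges strongly in $L^2_\loc$ and $\nabla_yu_j/E_j$ converges weakly. We have $\partial_iH=e_i^\top/r$ and $\nabla H:\nabla v=r^{-2}\dv_Sv$, while
\[
-\langle\omega_i\dv_Sv\rangle=\langle v\cdot e_i^\top\rangle=\frac{d-1}d\,\frac{a_i}r .
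\]
The limit is therefore
\begin{equation}
\label{eq:aweak}
\int\big(\partial_r\psi\,\partial_ra_i+\nabla_y\psi\cdot\nabla_ya_i\big)\,r^{d-3}\,dr\,dy=0 .
\end{equation}

Consider $\bar a(s,y)=a(|s|,y)$ on $B_1^{d-2}\times B_1^\ell$. By \eqref{eq:vbound} and \eqref{eq:growth}, its $W^{1,2}$ norm on $\{s\ne0\}$ is at most $C$. It belongs to $W^{1,2}$ across $\{s=0\}$: for $d=3$ it is an even reflection, and for $d\ge4$ that set has codimension at least two. Replacing $\psi(r,y)$ by $\psi(\max\{r,\tau\},y)$ and letting $\tau\to0$ extends \eqref{eq:aweak} to all test functions that are radial in $s$. Averaging over $O(d-2)$ shows that $\bar a$ is weakly harmonic. Interior estimates give the bounds for $a$. Since $\bar a$ is even in $s$, we have $\partial_ra(0,y)=0$, and so $|\partial_ra|\le Cr$.

\textbf{Step 2: balance of torques.} Divide \eqref{eq:torque} by $E_j$ and pass to the limit in the same way. Since $\langle\omega_i\,v\cdot e_k-\omega_k\,v\cdot e_i\rangle=\frac2dK_{ki}$, we get
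\[
\int_{\Cy_1}\nabla\psi\cdot\nabla K\,dX=0 .
\]
By \eqref{eq:vbound}, both $\nabla_yK$ and $\partial_rK+K/r$ are bounded in $L^2(\Cy_1)$. By \eqref{eq:growth},
\[
\int_{\Cy_1}\frac{|K|}r\,dX\le C\int_0^1r^{(d-3)/2}\,dr\le C .
\]
As the axis has codimension $d$, it follows that $K\in W^{1,1}(\Cy_1)$ with norm at most $C$. The truncation and averaging used in Step 1 show that $K$ is harmonic in $\Cy_1$. This gives the bounds for $K$.

\textbf{Step 3: the remaining modes.} Integration by parts on the sphere gives, for any tangent field $V$,
\[
\langle|\mathcal SV|^2\rangle=\frac12\langle JV\cdot V\rangle+\Big(\frac12-\frac1{d-1}\Big)\langle(\dv_SV)^2\rangle .
\]
Put $\Phi=\langle|v^{(3)}|^2\rangle$, regarded as a function on $\Cy_1\setminus\Sigma$. Since $\mathcal Sv=\mathcal Sv^{(3)}$, Proposition~\ref{prop:known}(ii) yields $\langle|\mathcal Sv|^2\rangle\ge2\Phi$. Hence $\int_{\Cy_1}\Phi/r^2\le C$.

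By \eqref{eq:jacobi},
\[
\tfrac12\Delta\Phi=\big\langle|\partial_rv^{(3)}|^2+|\nabla_yv^{(3)}|^2+r^{-2}Jv^{(3)}\cdot v^{(3)}\big\rangle .
\]
Using the spectral gap again, we find that off the axis
\begin{equation}
\label{eq:Phi}
\Delta\Phi\ge\frac{8\Phi}{r^2},\qquad\Delta\Phi\ge\frac1C\Big\langle|\nabla v^{(3)}|^2+\frac{|v^{(3)}|^2}{r^2}\Big\rangle .
\end{equation}
Test the second inequality with $\eta\chi_\tau$, where $0\le\eta\in C^\infty_c(\Cy_1)$ and $\chi_\tau(r)$ is a standard cut-off that vanishes for $r<\tau$ and equals $1$ for $r>2\tau$. The terms containing derivatives of $\chi_\tau$ are at most $C(\eta)\int_{\{r<2\tau\}}\Phi/r^2$, which tends to $0$ with $\tau$. Thus
\begin{equation}
\label{eq:Phiweak}
\int\eta\,\Big\langle|\nabla v^{(3)}|^2+\frac{|v^{(3)}|^2}{r^2}\Big\rangle\le C\int\Phi\,\Delta\eta .
\end{equation}
In particular $\Phi$ is subharmonic in $\Cy_1$, so $\Phi\le C$ on $\Cy_{3/4}$.

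Choose $\Lambda=\Lambda(n)$ with $\Phi\le\Lambda|X|^{4/n}$ on $\Cy_{3/4}\setminus B_{1/2}$. For $\delta>0$, the function
\[
f=\Phi-\Lambda|X|^{4/n}-\delta r^{2-d}
\]
is negative on $\partial B_{1/2}$ and near the axis. The function $r^{2-d}$ is harmonic off the axis, and $\Delta|X|^{4/n}\le8r^{-2}|X|^{4/n}$. By \eqref{eq:Phi}, we have $\Delta f>0$ wherever $f>0$, so $f$ has no positive maximum in $B_{1/2}$. Letting $\delta\to0$ gives $\Phi\le\Lambda|X|^{4/n}$ on $\Cy_{3/4}$. Finally, \eqref{eq:v3energy} follows from \eqref{eq:Phiweak}, with $\eta=1$ on $\Cy_\rho$ and $\eta$ supported in $\Cy_{3\rho/2}$.
\end{proof}

So far nothing is known about the singular sets of the maps $u_j$, beyond the fact that they lie near the axis. The key point is that this region carries a negligible part of the excess.

\begin{lemma}
\label{le:noconc}
We have
\[
\lim_{\tau\to0}\ \limsup_{j\to\infty}\ E_j^{-2}\int_{\{r<\tau,\ |y|<1/4\}}\D(u_j)=0 .
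\]
\end{lemma}

\begin{proof}
Let $\tau<1/8$ and $\psi=\chi(r/\tau)\eta(y)$. Here $\chi$ and $\eta$ are fixed smooth nonnegative cut-offs, with $\chi=1$ on $[0,1]$, $\chi=0$ on $[2,\infty)$, $\eta=1$ on $B^\ell_{1/4}$, and $\eta$ supported in $B^\ell_{1/2}$. Write $u=u_j$. Identity \eqref{eq:stat} with $\xi=(\psi x,0)$ reads
\begin{multline*}
\int\psi\big((d-2)|\nabla u|^2+2|\nabla_yu|^2\big)+r\,\partial_r\psi\,\big(|\nabla u|^2-2|\partial_ru|^2\big)\\
=2\int r\partial_ru\cdot(\nabla_y\psi\cdot\nabla_yu).
\end{multline*}
We substitute $(d-2)|\nabla u|^2=(d-2)\D(u)+N(u)$ and use \eqref{eq:null}. This gives
\begin{equation}
\label{eq:poho}
(d-2)\int\psi\,\D(u)\le-\int\partial_r\psi\,\langle G(u)\rangle+2\int|\nabla_y\psi|\,|r\partial_ru|\,|\nabla_yu|,
\end{equation}
where
\[
G(u)=r\big(|\nabla u|^2-2|\partial_ru|^2\big)-H\cdot(u\dv_xu-b).
\]
We estimate the two terms on the right of \eqref{eq:poho} separately.

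\textbf{The first term.} It is supported in $\{\tau\le r\le2\tau\}$, where $u$ is smooth for large $j$. Put $w=u-H$ and write $u=cH+t$ with $t\cdot H=0$, so that $1-c=|w|^2/2$. Then
\begin{align*}
\dv_xu&=\partial_rc+\frac{(d-1)c+\dv_St}r,\\
H\cdot b&=c\,\partial_rc+\frac{t\cdot\nabla^Sc-|t|^2}r,\\
|\nabla u|^2&=\frac{(d-1)(2c-1)+2\dv_St}{r^2}+|\nabla w|^2 .
\end{align*}
Averaging over the sphere and integrating by parts there, we obtain the exact formula
\[
r\langle G(u)\rangle=\big\langle r^2(|\nabla w|^2-2|\partial_rw|^2)-|t|^2-(d-1)(1-c)^2+2(1-c)\dv_St\big\rangle .
\]
The last two terms are $O(E_j^3)$. For a tangent field,
\[
|\nabla v|^2=|\partial_rv|^2+|\nabla_yv|^2+r^{-2}\big(|\nabla^Sv|^2+|v|^2\big).
\]
Hence, uniformly on the support of $\partial_r\psi$,
\[
E_j^{-2}\,r\langle G(u_j)\rangle\to Q(v):=\big\langle r^2|\nabla_yv|^2-r^2|\partial_rv|^2+|\nabla^Sv|^2\big\rangle .
\]
The three parts of $v$ lie in mutually orthogonal spectral subspaces of $J$, so $Q(v)=\sum_kQ(v^{(k)})$. Since $(\nabla^S)^*\nabla^Sa^\top=a^\top$,
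\begin{align}
Q(v^{(1)})&=\frac{d-1}d\Big(|\nabla_ya|^2-\Big|\partial_ra-\frac ar\Big|^2+\frac{|a|^2}{r^2}\Big)\nonumber\\
\label{eq:cancel}
&=\frac{d-1}d\Big(|\nabla_ya|^2-|\partial_ra|^2+\frac{2\,a\cdot\partial_ra}r\Big).
\end{align}
By Lemma~\ref{le:modes}, both $Q(v^{(1)})$ and $Q(v^{(2)})$ are bounded on $\Cy_{1/2}$. Also $|Q(v^{(3)})|\le r^2\langle|\nabla v^{(3)}|^2\rangle$. Therefore
\[
\limsup_j\,E_j^{-2}\Big|\int\partial_r\psi\,\langle G(u_j)\rangle\Big|\le C\tau^{d-2}+C\int_{\Cy_{1/2}\cap\{r<2\tau\}}|\nabla v^{(3)}|^2 .
\]
The right-hand side tends to $0$ with $\tau$, by \eqref{eq:v3energy}.

\textbf{The second term.} Apply Lemma~\ref{le:tube} on almost every slice, with $\rho=4\tau$, $\zeta=1$ on $B^d_{2\tau}$ and $|\nabla\zeta|\le C/\tau$. The deficit of a slice is at most $\D(u)$, and $|m|\le r|u-H|$. Integrating in $y$ gives
\[
\int_{\Cy_{1/2}\cap\{r<2\tau\}}|r\partial_ru_j|^2\le C\tau^2E_j^2+CE_j^2\int_{\Cy_{1/2}\cap\{2\tau<r<4\tau\}}|v_j|^2 .
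\]
Lemma~\ref{le:modes} gives $\langle|v|^2\rangle\le C/r^2$ on $\Cy_{1/2}$, so the last integral has a limit of size at most $C\tau^{d-2}$. Since $\|\nabla_yu_j\|_{L^2}\le E_j$, we conclude that
\[
\limsup_j\,E_j^{-2}\int|\nabla_y\psi|\,|r\partial_ru_j|\,|\nabla_yu_j|\le C\big(\tau^2+\tau^{d-2}\big)^{1/2}.
\]
This also tends to $0$ with $\tau$, and the lemma follows from \eqref{eq:poho}.
\end{proof}

\textbf{Comment:} Taken separately, the two terms $|a|^2/r^2$ that cancel in \eqref{eq:cancel} would contribute a quantity of order $\tau^{d-4}$, which is not small for $d=3$ or $d=4$. Their cancellation expresses the fact that a translated hedgehog has zero deficit. The remaining term $a\cdot\partial_ra/r$ is bounded because of the balance of forces.

\medskip
We first derive the two theorems from Proposition~\ref{prop:decay}, and then prove the proposition.

\begin{proof}[Proof of Theorem~\ref{th:local}]
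Fix $y_0\in B^\ell_1$, and let $\eps_0$ be small. We construct points $Z_i\in\R^d\times\{y_0\}$ and rotations $O_i\in SO(n)$ such that the maps $U_i(X)=u(Z_i+\theta^iO_iX)$ satisfy
\begin{equation}
\label{eq:iter}
E(U_i)\le\theta^{i\alpha}E(U_0),\qquad\theta^{-i}|Z_{i+1}-Z_i|+|O_{i+1}-O_i|\le2C_1E(U_i).
\end{equation}
Start with $Z_0=(0,y_0)$ and $O_0=I$. By \eqref{eq:Dclose} and Hardy's inequality in the variable $x$, we have $E(U_0)\le C\eps$. Given $U_i$, let $z$ and $O$ be provided by Proposition~\ref{prop:decay}. The previous steps give $|O_i-I|\le C\eps$. Hence there is $z'$ with $|z'|\le|z|$ and $O_i(z,z')\in\R^d\times\{0\}$. We set $Z_{i+1}=Z_i+\theta^iO_i(z,z')$ and $O_{i+1}=O_iO$, which gives \eqref{eq:iter}.

The sequences $Z_i$ and $O_i$ converge to limits $Z=(g(y_0),y_0)$ and $O_\infty$, with
\begin{equation}
\label{eq:limits}
\theta^{-i}|Z_i-Z|+|O_i-O_\infty|\le C\eps\,\theta^{i\alpha}.
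\end{equation}
This defines $g$, and $|g|\le C\eps$. Put $P=\pi O_\infty^T$.

(ii) Let $X\in\Gamma_Z$, and choose $i\ge0$ with $\theta^{i+1}/4<|X-Z|\le\theta^i/4$. The point $Y=\theta^{-i}O_\infty^T(X-Z)$ satisfies $|Y|\le1/4$ and $|\pi Y|\ge\theta/8$. By \eqref{eq:limits}, the point $Y_i=\theta^{-i}O_i^T(X-Z_i)$ is within $C\eps\theta^{i\alpha}$ of $Y$. So both points lie in
\[
A=\overline{\Cy_{1/2}}\cap\{r\ge\theta/16\}.
\]
By \eqref{eq:sup} applied to $U_i$, the map $u$ is smooth near $X$, and
\[
|u(X)-H_{P,Z}(X)|\le|U_i(Y_i)-H(Y_i)|+|H(Y_i)-H(Y)|\le C\eps\,\theta^{i\alpha}.
\]
This is \eqref{eq:rate}.

(iii) By Lemma~\ref{le:compact}, $U_i\to H$ in $W^{1,2}_\loc(\Cy_1)$. Given $R>0$ and a small $\rho>0$, choose $i$ with $\theta/4<R\rho\theta^{-i}\le1/4$. Then
\[
u(Z+\rho X)=U_i\big(\theta^{-i}O_i^T(Z-Z_i)+\rho\,\theta^{-i}O_i^TX\big),
\]
and $\rho\theta^{-i}$ stays in a compact subset of $(0,\infty)$. By \eqref{eq:limits} and the homogeneity of $H$, these maps converge to $H_{P,0}$ in $W^{1,2}(B_R)$ as $\rho\to0$.

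(i) By \eqref{eq:rate}, $u$ is discontinuous at $Z$. We have seen that it is smooth near every point of $\Gamma_Z$. By Proposition~\ref{prop:known}(i) and the smallness of $\eps$, it is also smooth in $\Cy_1\cap\{r>1/8\}$. So $Z$ is the only singular point in $B^d_1\times\{y_0\}$, and $\sing u\cap\Cy_1$ is the graph of $g$.

Now let $Z=(g(y),y)$ and $Z'=(g(y'),y')$, with $0<|y-y'|\le1/100$, and let $P$ and $P'$ be the corresponding matrices. Then $\rho:=|Z-Z'|\le1/50$. Since $Z'$ is singular, it does not lie in $\Gamma_Z$, and so $\rho\le\sqrt2\,|y-y'|$. For $e\in\Sp^{d-1}$, the point $X_e=Z+10\rho P^Te$ lies in $\Gamma_Z\cap\Gamma_{Z'}$, and $H_{P,Z}(X_e)=e$. Using \eqref{eq:rate} at both points gives
\[
|H_{P',Z'}(X_e)-e|\le C\eps\rho^\alpha .
\]
Hence the component of $P'(X_e-Z')$ orthogonal to $e$ has length at most $C\eps\rho^{1+\alpha}$. Since $X_e+X_{-e}=2Z$, the same is true of $P'(Z-Z')$. Choosing $e$ orthogonal to this vector, we find $|P'(Z-Z')|\le C\eps\rho^{1+\alpha}$.

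Write $P'=(P'_1,P'_2)$ with $P_1'\in\R^{d\times d}$, and put $\lambda(y')=-(P'_1)^{-1}P'_2$. Then $|\lambda(y')|\le C\eps$ and
\[
|g(y)-g(y')-\lambda(y')(y-y')|\le C\eps|y-y'|^{1+\alpha}.
\]
Because $|g|+|\lambda|\le C\eps$, this holds for all $y,y'\in B_1^\ell$. Thus $g$ is differentiable with $Dg=\lambda$. Comparing the affine approximations at $y$ and $y'$ on $B^\ell_1\cap B_{|y-y'|}(y)$ shows that $|\lambda(y)-\lambda(y')|\le C\eps|y-y'|^\alpha$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:entire}]
For large $j$, Theorem~\ref{th:local} applies to $u(R_j\,\cdot)$, with $\eps=\eps_j\to0$. By part (i), the set $\sing u\cap\Cy_{R_j}$ is a graph over $B^\ell_{R_j}$ with Lipschitz constant at most $C\eps_j$. Letting $j\to\infty$, we see that $\sing u=\{x_0\}\times\R^\ell$ for some $x_0\in\R^d$.

Let $X=(x,y)$ with $x\ne x_0$, and put $Z=(x_0,y)$. For large $j$ we have $X/R_j\in\Gamma_{Z/R_j}$. By part (ii), there are matrices $P_j\to\pi$ with $|u(X)-H_{P_j,Z}(X)|\le C\eps_j$. In the limit, $u(X)=(x-x_0)/|x-x_0|$.
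\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:decay}]
The constants $C_1$ and $\theta$ are specified below in terms of the constant in Lemma~\ref{le:modes}, so they depend only on $n$. Suppose that no $\eps_1$ works for them. Then the conclusion fails for a sequence $u_j$ with $E_j=E(u_j)\to0$. We have $E_j>0$, since otherwise $u_j=H$ and we could take $z=0$ and $O=I$. Pass to a subsequence to which Lemmas~\ref{le:blowup}--\ref{le:noconc} apply.

Put $a_0=a(0,0)$, $a_1=D_ya(0,0)\in\R^{d\times\ell}$ and $K_0=K(0,0)$, and define
\[
M=\begin{pmatrix}-K_0&-a_1\\ a_1^T&0\end{pmatrix},\qquad O_j=\exp(E_jM)\in SO(n),\qquad z_j=-E_ja_0 .
\]
By Lemma~\ref{le:modes}, we have $|z_j|+|O_j-I|\le C_1E_j$ for a constant $C_1=C_1(n)$. Since the conclusion fails, there are $z_j'$ with $|z'_j|\le|z_j|$ such that the maps
\[
\tilde u_j(X)=u_j\big((z_j,z'_j)+O_jX\big)
\]
satisfy
\begin{equation}
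\label{eq:contra}
E\big(\tilde u_j(\theta\,\cdot)\big)^2>\theta^{2/n}E_j^2 .
\end{equation}

The derivative of $H$ in a direction $(p,q)\in\R^d\times\R^\ell$ is $p^\top/r$. Hence $(\tilde u_j-H)/E_j$ converges smoothly on compact subsets of $\Cy_1\setminus\Sigma$ to
\[
\tilde v=\frac{\tilde a^\top}r+(K-K_0)\,\omega+v^{(3)},\qquad\tilde a=a-a_0-a_1y .
\]
The computation leading to \eqref{eq:Dlimit} gives $E_j^{-2}\D(\tilde u_j)\to\D'(\tilde v)$ locally uniformly off the axis. Near the axis we use \eqref{eq:Drot}. For $\theta<1/8$, small $\tau$ and large $j$,
\[
E_j^{-2}\int_{\Cy_\theta\cap\{r<\tau\}}\D(\tilde u_j)\le\int_{\{r<2\tau,\ |y|<1/4\}}2E_j^{-2}\D(u_j)+C|\nabla u_j|^2 .
\]
By Lemmas~\ref{le:compact} and~\ref{le:noconc}, the upper limit in $j$ of the right-hand side tends to $0$ with $\tau$. Therefore
\begin{equation}
\label{eq:limE}
\limsup_j\frac{E\big(\tilde u_j(\theta\,\cdot)\big)^2}{E_j^2}\le\theta^{2-n}\int_{\Cy_\theta}\D'(\tilde v)+\theta^{-n}\int_{\Cy_\theta\cap\{r>\theta/2\}}|\tilde v|^2 .
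\end{equation}

It remains to estimate the right-hand side. By Lemma~\ref{le:modes}, on $\Cy_{1/2}$ we have
\[
|\tilde a|\le C|X|^2,\qquad|\partial_r\tilde a|+|\nabla_y\tilde a|+|K-K_0|\le C|X|,\qquad|\nabla K|\le C .
\]
The operators $\mathcal S$ and $\mathcal W$ annihilate $\tilde a^\top$, so
\[
\D'(\tilde a^\top/r)\le r^{-2}\big(|\partial_r\tilde a|^2+|\nabla_y\tilde a|^2\big).
\]
For the other two parts we use $\D'(V)\le C(|\nabla V|^2+r^{-2}|V|^2)$. Altogether,
\[
\D'(\tilde v)\le C\Big(\frac{|X|^2}{r^2}+|\nabla v^{(3)}|^2+\frac{|v^{(3)}|^2}{r^2}\Big).
\]
Since $d\ge3$, the integral of $|X|^2/r^2$ over $\Cy_\theta$ is at most $C\theta^n$. Also $|\tilde v|\le C\theta+|v^{(3)}|$ on $\Cy_\theta\cap\{r>\theta/2\}$. By \eqref{eq:modes} and \eqref{eq:v3energy}, the right-hand side of \eqref{eq:limE} is at most $C_2\theta^{4/n}$, with $C_2=C_2(n)$. We take $\theta\in(0,\frac18)$ such that $C_2\theta^{2/n}<1$. Then \eqref{eq:limE} contradicts \eqref{eq:contra}.
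\end{proof}

\section{Conclusions}
\label{sec:4}

Theorem~\ref{th:entire} removes both the restriction $d\le7$ and the minimizing assumption from the rigidity theorem of \cite{li}, and extends it to singular sets of any dimension. Theorem~\ref{th:local} shows that, among stationary maps, a small perturbation cannot split a hedgehog, open a gap in its singular set or create further singularities nearby. The proofs use no classification of tangent maps and no prior information on the size of the singular set.

The dimension of the target is essential. There are smooth equivariant harmonic maps from $\R^d$ to $\Sp^d$ whose blow-down is the equator map $(x/|x|,0)$ \cite{jk}, so both theorems fail once the map can escape into one more direction. Stationarity cannot be dropped from Theorem~\ref{th:local} either. If $d=n=3$ and $\varphi$ is a non-isometric conformal map of $\Sp^2$ close to the identity, then $\varphi\circ H$ is weakly harmonic and close to $H$ in $W^{1,2}$, but it violates (ii) and (iii).

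We have made no attempt to optimize the exponent $\alpha$. We also leave open whether strong convergence in Theorem~\ref{th:entire} can be weakened to weak convergence, which would allow energy to concentrate in codimension two at infinity.

\end{document}
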